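\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Extend}{\textsc{Extend}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Gaussian elimination with polynomial growth\\ using nested determinantal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the choice of pivots in the Gaussian elimination of an arbitrary invertible $n\times n$ matrix. The growth factor, which governs rounding errors, can be exponential with partial pivoting, and the guarantees for complete and rook pivoting are quasi-polynomial. Elimination is interpolation in a nested sequence of spaces, and a projection determinantal point process (DPP) gives good interpolation points for any one of these spaces. We first show that a sample from the DPP of a space can be completed, exactly and in polynomial time, into a sample from the DPP of any larger space. This gives a randomized row pivoting rule that reads the columns one at a time, uses $O(n^4)$ operations, and has growth factor at most $n^2$ with probability at least $1/2$, for every matrix. A two-level variant has expected growth factor $O(n^4)$ and uses $O(n^3)$ operations with fast matrix multiplication. Finally, taking a mixture as reference measure, we compute for arbitrary nested spaces on a finite set one sequence of interpolation points whose Lebesgue constants are $O(k^2\log^2 k)$ in every dimension $k$.
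\end{abstract}

\section{Introduction}

Let $A$ be an invertible real $n\times n$ matrix with columns $a_1,\dots,a_n$. A row pivoting strategy produces an ordering $x_1,\dots,x_n$ of the rows, and step $k$ of Gaussian elimination uses the row $x_k$ to eliminate the $k$-th unknown. With $A^{(0)}=A$ and $e_i$ the canonical vectors, this reads
\begin{equation}\label{eq:elimination}
A^{(k)}=A^{(k-1)}-\ell_k\, e_{x_k}^TA^{(k-1)},\qquad \ell_k=\frac{A^{(k-1)}e_k}{A^{(k-1)}_{x_k,k}} ,
\end{equation}
so that $A^{(k)}$ is the $k$-th Schur complement, padded with zeros. The backward error of the method in finite precision is governed by the growth factor \cite{wilkinson,higham}
$$
\rho=\max_{0\le k<n}\frac{\Vert A^{(k)}\Vert_{\max}}{\Vert A\Vert_{\max}},\qquad \Vert A\Vert_{\max}=\max_{i,j}|A_{ij}|.
$$
For a Hadamard matrix, $\rho\ge n$ whatever the pivots \cite{highamhigham}. A basic question is whether some pivoting strategy, running in polynomial time, achieves a growth factor polynomial in $n$ on every matrix.

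The classical strategies are greedy. Partial pivoting takes the largest entry of the current column, and its worst-case growth is $2^{n-1}$. Complete pivoting and rook pivoting also exchange columns. They satisfy $\rho\le n^{O(\log n)}$ \cite{wilkinson,foster}, and the constant in the exponent for complete pivoting was lowered in \cite{bisain}. Polynomial bounds hold for random or randomly perturbed matrices \cite{sankar,huang}, but they say nothing about a given matrix. Recently, Shah and Urschel \cite{shah} showed that the worst-case growth of complete and rook pivoting is indeed quasi-polynomial, that every matrix nevertheless has a row ordering with polynomial growth, and that finding an optimal ordering is NP-hard.\footnote{This account of \cite{shah} is given from memory, and we have not compared constants with that paper. No proof below depends on it.} To our knowledge, no polynomial-time strategy with polynomial growth was known.

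The question belongs to approximation theory as well. Let $V_k=\mathrm{span}\{a_1,\dots,a_k\}$ and $S_k=\{x_1,\dots,x_k\}$. The $j$-th column of $A^{(k)}$ is the error made by interpolating $a_j$ in $V_k$ at the points $S_k$. We therefore need one sequence of points whose initial segments are good for all the spaces $V_1\subset\dots\subset V_n$. In this language, partial pivoting gives discrete Leja points \cite{bos} and the points of the empirical interpolation method \cite{barrault,maday}, for which the general bound on the Lebesgue constant is $2^k-1$. Nested samples with good stability are known when a logarithmic oversampling is allowed \cite{arras,migliorati}. Without oversampling, the construction of \cite{dolbeault} gives polynomial bounds for one space at a time, but it is not hierarchical.

Our starting point is the approach of Nouy and Michel \cite{nouy}, who draw the points from the projection determinantal point process (DPP) of the approximation space, and who mix reference measures in order to obtain several guarantees from one sample. When $S$ follows the DPP $\gamma_V$ of a $k$-dimensional space $V$, the expected squared error of interpolation is at most $k+1$ times the squared error of best approximation \cite{deshpande,derezinski}. This fact also underlies adaptive randomized pivoting for low-rank approximation \cite{cortinovis,epperly}. It would answer our question if we could draw \emph{nested} sets with $S_k\sim\gamma_{V_k}$ for every $k$.

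The usual sequential sampler of $\gamma_{V_n}$ does not do this, since it lists the points in a uniformly random order. One can extend a given set by a conditional DPP, as is done for column selection in \cite{grigori}, but the extended set then has a different distribution, and the error bounds of successive extensions multiply. On the other hand, Lyons \cite{lyons} proved, by the method of Feder and Mihail \cite{feder}, that $\gamma_W$ stochastically dominates $\gamma_V$ when $V\subset W$. Nested sets with the right distributions therefore exist, and so do good orderings. We claim no novelty for this existence statement. The coupling is obtained from the max-flow min-cut theorem on a network of exponential size, and Lyons raised the question of finding a natural one.

The first contribution of this paper is an explicit coupling (Theorem \ref{th:coupling}). Given $S\sim\gamma_V$, it returns a set $T\supset S$ with distribution exactly $\gamma_W$. It inspects the coordinates of $S$ one by one, in a random order whose probabilities are read from the diagonals of two orthogonal projections. On a set of $N$ points it uses $O(N^3)$ operations.

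The second contribution is a positive answer to the pivoting question. We obtain $\rho\le n^2$ with probability at least $1/2$ in $O(n^4)$ operations, by a rule that only exchanges rows and that chooses the $k$-th pivot from the first $k$ columns (Theorem \ref{th:pivoting}). We then reduce the cost to $O(n^3)$, the order of the elimination itself, using fast matrix multiplication and at the price of a larger exponent in the growth (Theorem \ref{th:cubic}). The same coupling gives hierarchical interpolation with the optimal factor $k+1$ in every dimension, and with Lebesgue constants $O(k^2\log^2k)$ for a suitable mixture measure (Theorem \ref{th:hierarchical} and Corollary \ref{cor:mixture}).

Our strategies are randomized. Their cost counts exact arithmetic operations, comparisons and uniform draws in $[0,1]$. We do not analyze the selection of the pivots in floating point arithmetic, and we do not determine the best exponent of $n$ in the growth factor, which lies between $1$ and $2$.

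The paper is organized as follows. Section \ref{sec:prelim} relates elimination to interpolation, and Section \ref{sec:dpp} recalls the facts we need on projection DPPs. The coupling is constructed in Section \ref{sec:coupling}. It is applied to pivoting in Section \ref{sec:pivoting} and to hierarchical interpolation in Section \ref{sec:hierarchical}. Section \ref{sec:example} works out a small example.

\section{Preliminary results on elimination and interpolation}\label{sec:prelim}

Let $\Xc$ be a set of $N$ points, and equip $\Rbb^\Xc$ with the Euclidean norm $\Vert\cdot\Vert$. For matrices, $\Vert\cdot\Vert_2$ and $\Vert\cdot\Vert_F$ are the spectral and Frobenius norms. Let $V\subset\Rbb^\Xc$ be a subspace of dimension $k$, and $P_V$ the orthogonal projection onto $V$. A set $S$ of $k$ points is \emph{unisolvent} for $V$ if no nonzero element of $V$ vanishes on $S$. In that case every $f\in\Rbb^\Xc$ agrees on $S$ with a unique element $\Pi_{V,S}f$ of $V$, and we call $R_{V,S}=I-\Pi_{V,S}$ the \emph{residual operator}. Thus $R_{V,S}f$ is the unique vector that vanishes on $S$ and differs from $f$ by an element of $V$.

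For the matrix $A$ we take $\Xc=\{1,\dots,n\}$, $V_0=\{0\}$ and $S_0=\emptyset$. An ordering is \emph{admissible} if $S_k$ is unisolvent for $V_k$ for every $k$. We then write
$$
R_k=R_{V_k,S_k},\qquad Z=\sum_{k=0}^{n-1}\Vert R_k\Vert_F^2 .
$$
Note that $R_0=I$ and $R_n=0$. We let $L$ be the unit lower triangular factor in the LU factorization of the reordered matrix. The quantity $Z$ controls both $\rho$ and the conditioning of $L$.

\begin{lemma}\label{lem:elimination}
For an admissible ordering, no pivot vanishes and $A^{(k)}=R_kA$ for every $k$. Moreover,
$$
\rho\le\sqrt n\max_{0\le k<n}\Vert R_k\Vert_2\le\sqrt{nZ},\qquad \Vert L\Vert_F^2\le Z,\qquad \Vert L^{-1}\Vert_F^2\le Z .
$$
\end{lemma}
\begin{proof}
Suppose that $A^{(k-1)}=R_{k-1}A$. The column $R_{k-1}a_k$ is a nonzero element of $V_k$ that vanishes on $S_{k-1}$. By unisolvence it does not vanish at $x_k$, so the pivot is nonzero and $\ell_k=\Pi_{V_k,S_k}e_{x_k}$. By \eqref{eq:elimination}, the $j$-th column of $A^{(k)}$ vanishes on $S_k$ and differs from $a_j$ by an element of $V_k$. Hence $A^{(k)}=R_kA$. The bound on $\rho$ follows from $\Vert a_j\Vert\le\sqrt n\Vert A\Vert_{\max}$.

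Summing \eqref{eq:elimination} over $k$ gives $A=\sum_{k=1}^n\ell_k\,e_{x_k}^TR_{k-1}A$. So, up to the ordering of coordinates, $L$ has columns $\ell_k$ and $L^{-1}$ has rows $e_{x_k}^TR_{k-1}$. This gives $\Vert L^{-1}\Vert_F^2\le Z$. Finally, $\ell_k=e_{x_k}-R_ke_{x_k}$ is a sum of two vectors with disjoint supports, so that $\Vert L\Vert_F^2\le n+\sum_{k=1}^{n}\Vert R_k\Vert_F^2=Z$.
\end{proof}

The next lemma describes the effect of ordering the rows inside a block. It is only used in Section \ref{sec:cubic}.

\begin{lemma}\label{lem:block}
Let $S\subset S'$ be unisolvent for $V_k$ and $V_{k+m}$ respectively, with residual operators $R$ and $R'$. Let $J:\Rbb^{S'\setminus S}\to\Rbb^n$ be the extension by zero. Then the $m\times m$ matrix
$$
C=J^TR\,(a_{k+1},\dots,a_{k+m})
$$
is invertible. If $y_1,\dots,y_m$ is an admissible ordering for $C$, with residual operators $R^C_j$, then for $0\le j\le m$ the set $S\cup\{y_1,\dots,y_j\}$ is unisolvent for $V_{k+j}$, with residual operator
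\begin{equation}\label{eq:block}
R'+(I-R')\,J\,R_j^C\,J^TR .
\end{equation}
\end{lemma}
\begin{proof}
The space $H_j$ of the elements of $V_{k+j}$ that vanish on $S$ has basis $Ra_{k+1},\dots,Ra_{k+j}$. Since $S'$ is unisolvent, $J^T$ is a bijection from $H_m$ onto $\Rbb^{S'\setminus S}$, with inverse $(I-R')J$. Hence $C$ is invertible, and $J^TH_j$ is the span of its first $j$ columns. If $v\in V_{k+j}$ vanishes on $S\cup\{y_1,\dots,y_j\}$, then $v\in H_j$, and $J^Tv=0$ by admissibility. Thus $v=0$, which proves unisolvence.

Let $r$ be the image of a vector $f$ under \eqref{eq:block}. On $S'$ it coincides with $JR_j^CJ^TRf$, so it vanishes on $S\cup\{y_1,\dots,y_j\}$. We have $R'R=R'$, and $Rf$ coincides with $JJ^TRf$ on $S'$. Therefore $Rf=R'f+(I-R')JJ^TRf$, and
$$
Rf-r=(I-R')J(I-R_j^C)J^TRf\in H_j .
$$
It follows that $f-r\in V_{k+j}$, so $r$ is the residual of $f$.
\end{proof}

\section{Interpolation with determinantal point processes}\label{sec:dpp}

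Let $V\subset\Rbb^\Xc$ have dimension $k$, and let the columns of $B$ be a basis of $V$. Write $B_S$ for the rows of $B$ indexed by $S$. The projection DPP of $V$ is the distribution on sets of $k$ points given by
$$
\gamma_V(S)=\frac{\det(B_S)^2}{\det(B^TB)} .
$$
It has total mass one by the Cauchy--Binet formula, it does not depend on the basis, and its support consists of the unisolvent sets. For $V=\{0\}$ it is the point mass at $\emptyset$. We denote by $\xi_i\in\{0,1\}$ the indicator that the random set contains $i$, and we define
\begin{equation}\label{eq:minors}
V^{i,1}=(V\cap e_i^\perp)+\Rbb e_i,\qquad V^{i,0}=(V+\Rbb e_i)\cap e_i^\perp .
\end{equation}
Both operations preserve inclusions: $V\subset W$ implies $V^{i,s}\subset W^{i,s}$. The two propositions of this section are known. The first one shows that projection DPPs are stable under conditioning (see \cite{lyons}, and \cite{poulson} for its use in sampling).

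\begin{proposition}\label{prop:conditioning}
Let $z=P_Ve_i$ and $p_i=(P_V)_{ii}$. Then $\gamma_V(\xi_i=1)=p_i$. If $\gamma_V(\xi_i=s)>0$, then $\gamma_V(\,\cdot\mid\xi_i=s)=\gamma_{V^{i,s}}$. Moreover, when $p_i>0$ and $p_i<1$ respectively,
\begin{equation}\label{eq:update}
P_{V^{i,1}}=P_V-\frac{zz^T}{p_i}+e_ie_i^T,\qquad
P_{V^{i,0}}=P_V+\frac{(e_i-z)(e_i-z)^T}{1-p_i}-e_ie_i^T .
\end{equation}
\end{proposition}
\begin{proof}
See Appendix \ref{app:dpp}.
\end{proof}

The second one is the error bound of \cite{deshpande,derezinski}.

\begin{proposition}\label{prop:error}
If $S\sim\gamma_V$ and $\dim V=k$, then for every $f\in\Rbb^\Xc$,
$$
\Ebb\big(\Vert R_{V,S}f\Vert^2\big)\le(k+1)\dist(f,V)^2 .
$$
In particular, $\Ebb(\Vert R_{V,S}\Vert_F^2)\le(k+1)(N-k)$.
\end{proposition}
\begin{proof}
See Appendix \ref{app:dpp}.
\end{proof}

\section{An explicit monotone coupling of determinantal point processes}\label{sec:coupling}

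Let $V\subset W$ be subspaces of $\Rbb^\Xc$, and let $S$ be unisolvent for $V$. The procedure $\Extend(V,W,S)$ is the following loop.
\begin{enumerate}
\item Set $p_i=(P_V)_{ii}$ and $q_i=(P_W)_{ii}$, so that $p_i\le q_i$. Let $F=\{i\in\Xc:0<q_i<1\}$.
\item If $F$ is empty, return $T=\{i:q_i=1\}$.
\item If $p_i=q_i$ for some $i\in F$, select one such index uniformly at random. Otherwise, select $i\in F$ with probability proportional to
\begin{equation}\label{eq:weights}
c_i=\frac{q_i(1-q_i)}{q_i-p_i}.
\end{equation}
\item Set $s=1$ if $i\in S$ and $s=0$ otherwise. Replace $(V,W)$ by $(V^{i,s},W^{i,s})$ and go back to step 1.
\end{enumerate}
Each pass copies one coordinate of $S$ into $T$. The value of this coordinate is drawn with the wrong probability, $p_i$ instead of $q_i$. The weights \eqref{eq:weights} are chosen so that the resulting errors cancel when we average over $i$.

\begin{theorem}\label{th:coupling}
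The procedure stops after at most $N$ passes, and its output $T$ contains $S$. If $S\sim\gamma_V$, and the selections in step 3 use independent randomness, then $T\sim\gamma_W$. Given $P_V$ and $P_W$, the cost is $O(N^3)$ operations.
\end{theorem}
\begin{proof}
We first check that $V\subset W$ and $\gamma_V(S)>0$ hold throughout. In step 4, the event $\xi_i=s$ has positive probability under $\gamma_V$ because it contains $S$, and under $\gamma_W$ because $i\in F$. By Proposition \ref{prop:conditioning}, the new pair of distributions is obtained by conditioning the old one on this event. So $S$ keeps a positive probability, and the inclusion is preserved by \eqref{eq:minors}.

Conditioning removes $i$ from $F$, and a coordinate that is deterministic remains so. Hence $|F|$ decreases at each pass. Each pass costs $O(N^2)$ operations by \eqref{eq:update}. At the last pass, every $i\in S$ satisfies $q_i\ge p_i\ge\gamma_V(S)>0$, and therefore $q_i=1$. This proves $S\subset T$.

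We now prove that $T\sim\gamma_W$, by induction on $|F|$. If $F$ is empty, $\gamma_W$ is the point mass at the returned set. Otherwise, let $\theta_i$ be the probability of selecting $i$ at the first pass. It depends on $V$ and $W$, but not on $S$. Thus, given that $i$ is selected and that the value $s$ is found, $S$ has distribution $\gamma_{V^{i,s}}$. By the induction hypothesis, the output then has distribution $\gamma_{W^{i,s}}=\gamma_W(\,\cdot\mid\xi_i=s)$.

Fix a set $T_0$, and let $t_i\in\{0,1\}$ be the indicator of $i\in T_0$. Only the value $s=t_i$ can lead to $T_0$, so that
\begin{equation}\label{eq:law}
\Pbb(T=T_0)=\gamma_W(T_0)\sum_{i\in F}\theta_i\,r_i,\qquad r_i=\frac{\gamma_V(\xi_i=t_i)}{\gamma_W(\xi_i=t_i)} .
\end{equation}
The ratio $r_i$ equals $p_i/q_i$ if $t_i=1$ and $(1-p_i)/(1-q_i)$ if $t_i=0$. In both cases,
\begin{equation}\label{eq:ratio}
r_i=1-\frac{q_i-p_i}{q_i(1-q_i)}\,(t_i-q_i).
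\end{equation}
It remains to show that $\sum_{i\in F}\theta_ir_i=1$ when $\gamma_W(T_0)>0$. If $p_i=q_i$ for some $i\in F$, then $r_i=1$ for every index that can be selected, and we are done. Otherwise $\theta_i=c_i/c$ with $c=\sum_{j\in F}c_j$, and \eqref{eq:ratio} gives
$$
\sum_{i\in F}\theta_ir_i=1-\frac1c\sum_{i\in F}(t_i-q_i).
$$
Since $\gamma_W(T_0)>0$, we have $t_i=q_i$ for $i\notin F$, and $|T_0|=\dim W$. Therefore
\begin{equation}\label{eq:cancel}
\sum_{i\in F}(t_i-q_i)=\sum_{i\in\Xc}(t_i-q_i)=|T_0|-\operatorname{tr}(P_W)=0 ,
\end{equation}
and \eqref{eq:law} reduces to $\Pbb(T=T_0)=\gamma_W(T_0)$.
\end{proof}

\begin{remark}
The cancellation \eqref{eq:cancel} comes from the argument of Feder and Mihail \cite{feder}. They use the fixed cardinality of the random set to find, for a given increasing event, a coordinate on which their induction can condition. With the weights \eqref{eq:weights}, one random coordinate serves for all events at once, and this is what turns the induction into a sampler. The resulting coupling involves no choice of bases and no ordering of $\Xc$. In particular, it is invariant under every permutation of $\Xc$ that preserves $V$ and $W$.
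\end{remark}

\begin{remark}[Bit complexity]\label{rem:bits}
Suppose that the indices in $I_1$ have been found in $S$, and those in $I_0$ outside $S$. The current space $V$ consists of the vectors that vanish on $I_0$ and agree, outside $I_0\cup I_1$, with an element of the initial space that vanishes on $I_1$. The same holds for $W$. If the initial spaces have rational bases, all the projections and probabilities are therefore rational, of polynomial size. The procedure then runs in expected polynomial time with unbiased random bits.
\end{remark}

\section{Pivoting with nested determinantal point processes}\label{sec:pivoting}

\subsection{Selection of the pivots column by column}

Starting from $S_0=\emptyset$, we draw successively
\begin{equation}\label{eq:chain}
S_k=\Extend(V_{k-1},V_k,S_{k-1}),\qquad k=1,\dots,n,
\end{equation}
and we let $x_k$ be the unique element of $S_k\setminus S_{k-1}$. The choice of $x_k$ does not use the columns $a_{k+1},\dots,a_n$.

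\begin{theorem}\label{th:pivoting}
Let $A$ be any invertible $n\times n$ matrix. The ordering defined by \eqref{eq:chain} is admissible and is computed in $O(n^4)$ operations. For all $j$ and $k$,
\begin{equation}\label{eq:column}
\Ebb\big(\Vert A^{(k)}e_j\Vert^2\big)\le(k+1)\dist(a_j,V_k)^2 .
\end{equation}
Moreover, with $\tau_n=n(n+1)(n+2)/6$,
$$
\Ebb(Z)\le\tau_n,\qquad \Ebb(\rho^2)\le n\tau_n,\qquad \Ebb\big(\Vert L\Vert_F\Vert L^{-1}\Vert_F\big)\le\tau_n .
$$
In particular, for $n\ge2$, we have $\rho\le n^2$ with probability at least $1/2$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:coupling} and induction on $k$, the sets $S_k$ are nested and $S_k\sim\gamma_{V_k}$. They are therefore unisolvent. The projections are given by $P_{V_k}=P_{V_{k-1}}+gg^T/\Vert g\Vert^2$, where $g=a_k-P_{V_{k-1}}a_k$. The cost is thus dominated by the $n$ calls to $\Extend$.

Lemma \ref{lem:elimination} and Proposition \ref{prop:error} give \eqref{eq:column}, as well as
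$$
\Ebb(Z)\le\sum_{k=0}^{n-1}(k+1)(n-k)=\tau_n .
$$
The bounds on $\rho$ and $L$ follow from Lemma \ref{lem:elimination}. Finally, Markov's inequality gives $\Pbb(\rho>n^2)\le(n+1)(n+2)/(6n^2)$, which is at most $1/2$ for $n\ge2$.
\end{proof}

The growth factor of an ordering is computed in $O(n^3)$ operations by running the elimination. We can therefore repeat the draw until it succeeds, which takes at most two trials on average.

\begin{corollary}
There is a randomized algorithm that, for every invertible $n\times n$ matrix, always returns a row ordering with $\rho\le n^2$, in an expected number of operations $O(n^4)$. For rational matrices it runs in expected polynomial time in the bit model.
\end{corollary}

\subsection{Selection of the pivots by blocks}\label{sec:cubic}

Theorem \ref{th:coupling} allows any gap between the dimensions of $V$ and $W$. We use this to reduce the number of calls on the full set of rows. Let
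$$
b=\lceil n^{2/3}\rceil,\qquad h=\lceil n/b\rceil,\qquad k_j=\min(jb,n)\quad(0\le j\le h).
$$
In a first stage, we set $S_0=\emptyset$ and draw
$$
S_{k_j}=\Extend(V_{k_{j-1}},V_{k_j},S_{k_{j-1}}),\qquad j=1,\dots,h .
$$
In a second stage, for each $j$, we form the matrix $C_j$ associated by Lemma \ref{lem:block} with the pair $S_{k_{j-1}}\subset S_{k_j}$. We order its rows by applying \eqref{eq:chain} to $C_j$. The concatenation of these $h$ orderings is an ordering of the rows of $A$.

We use the following result of Coppersmith and Winograd \cite{coppersmith}: two $b\times b$ matrices can be multiplied in $O(b^{2.376})$ operations. The exponent $5/2$ is sufficient for us.

\begin{theorem}\label{th:cubic}
For every invertible $n\times n$ matrix, the two-stage ordering is admissible and satisfies
$$
\Ebb(\rho)\le9n^4 .
$$
It is computed in $O(n^3)$ operations with fast matrix multiplication, and in $O(n^{10/3})$ operations with classical multiplication.
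\end{theorem}
\begin{proof}
Admissibility follows from Lemma \ref{lem:block}. Let $M=\max_j\Vert R_{k_j}\Vert_2$. Let $G$ be the largest spectral norm of the residual operators of the matrices $C_1,\dots,C_h$. Both numbers are at least $1$, and \eqref{eq:block} gives, for every $k$,
$$
\Vert R_k\Vert_2\le M+(1+M)GM\le3M^2G .
$$
Since $S_{k_j}\sim\gamma_{V_{k_j}}$, Proposition \ref{prop:error} gives $\Ebb(M^2)\le\sum_{j<h}(k_j+1)(n-k_j)\le hn^2$. The number $M$ and the matrices $C_j$ are determined by the first stage. Conditionally on that stage, Theorem \ref{th:pivoting} bounds the expectation of $G^2$ by $h\tau_b\le hb^3$, and so that of $G$ by $(hb^3)^{1/2}$. Using Lemma \ref{lem:elimination} and $hb\le2n$, we obtain
$$
\Ebb(\rho)\le3\sqrt n\;hn^2\,(hb^3)^{1/2}=3n^{5/2}(hb)^{3/2}\le9n^4 .
$$

We now count the operations. The projections $P_{V_k}$ cost $O(n^3)$ in total. The matrix $C_j$ is a submatrix of $A^{(k_{j-1})}$. It is obtained by running \eqref{eq:elimination} on each block as soon as that block is ordered, again for $O(n^3)$ in total. Ordering the blocks costs $O(hb^4)=O(n^3)$. With classical multiplication, the first stage costs $O(hn^3)=O(n^{10/3})$.

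To accelerate the first stage, we delay the updates \eqref{eq:update}. A pass of $\Extend$ only needs the diagonal and one column of each of the two projections. We store each projection as an explicit matrix plus at most $2b$ pending terms of rank one, and we store its diagonal separately. A column is then obtained in $O(nb)$ operations, and the diagonal is updated in $O(n)$. After every $b$ passes, we add the pending terms to the explicit matrix. This is the product of an $n\times2b$ matrix by a $2b\times n$ matrix, which amounts to $O(h^2)$ products of size $b\times b$. One call therefore costs
$$
O\big(n\cdot nb+h\cdot h^2b^{5/2}\big)=O(n^{8/3}),
$$
and the $h=O(n^{1/3})$ calls cost $O(n^3)$.
\end{proof}

As before, repeating the draw gives $\rho\le18n^4$ with certainty, after at most two trials on average.

\section{Hierarchical interpolation with a mixture of reference measures}\label{sec:hierarchical}

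We now let $V_1\subset\dots\subset V_n$ be arbitrary spaces of functions on a set $\Xc$ of $N$ candidate points, with $\dim V_k=k$. Here $N$ may be much larger than $n$, and we want bounds that do not depend on it. For a probability measure $\mu$ on $\Xc$, let
$$
\Vert f\Vert_\mu^2=\sum_{x\in\Xc}\mu(x)f(x)^2,\qquad
K_k(\mu)=\max_{x\in\Xc}\ \sup_{v\in V_k\setminus\{0\}}\frac{v(x)^2}{\Vert v\Vert_\mu^2}.
$$
Assume that $\mu$ is positive at every point, and let $D$ be the diagonal matrix with entries $\mu(x)^{1/2}$. We draw $x_1,\dots,x_n$ by applying \eqref{eq:chain} to the spaces $DV_k$. Given $D$, this takes $O(nN^3)$ operations. Each $S_k$ then follows the projection DPP of $V_k$ with reference measure $\mu$, as in \cite{nouy}. We write $\Pi_k=\Pi_{V_k,S_k}$. The Lagrange functions are $\Pi_ke_y$ for $y\in S_k$, and the Lebesgue constant is
$$
\Lambda_k=\max_{x\in\Xc}\sum_{y\in S_k}|(\Pi_ke_y)(x)| .
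$$

\begin{theorem}\label{th:hierarchical}
For every $1\le k\le n$ and every fixed function $f$,
$$
\Ebb\big(\Vert f-\Pi_kf\Vert_\mu^2\big)\le(k+1)\min_{v\in V_k}\Vert f-v\Vert_\mu^2,\qquad
\Ebb(\Lambda_k^2)\le k^2K_k(\mu).
$$
\end{theorem}
\begin{proof}
We have $\Pi_{DV_k,S_k}D=D\Pi_k$ and $\Vert Df\Vert=\Vert f\Vert_\mu$. So the first inequality is Proposition \ref{prop:error} applied to $Df$.

Let $Y=\sum_{y\in S_k}\Vert\Pi_ke_y\Vert_\mu^2$. The quantity $\Vert e_y-\Pi_ke_y\Vert_\mu^2$ equals $\Vert\Pi_ke_y\Vert_\mu^2-\mu(y)$ if $y\in S_k$, and $\mu(y)$ otherwise. Its sum over $y\in\Xc$ is therefore $Y+1-2\mu(S_k)$. By Proposition \ref{prop:conditioning},
$$
\min_{v\in V_k}\Vert e_y-v\Vert_\mu^2=\mu(y)\big(1-(P_{DV_k})_{yy}\big)=\mu(y)\,\Pbb(y\notin S_k).
$$
We sum the first inequality over $f=e_y$. With $\alpha=\Ebb(\mu(S_k))$, this gives $\Ebb(Y)+1-2\alpha\le(k+1)(1-\alpha)$, that is $\Ebb(Y)\le k-(k-1)\alpha\le k$. Finally, the definition of $K_k(\mu)$ and the Cauchy--Schwarz inequality give $\Lambda_k^2\le kK_k(\mu)Y$.
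\end{proof}

\begin{example}
The factor $k+1$ cannot be improved, even for a single space. Let $\mu$ be uniform on $k+1$ points, let $V_k$ be the space of functions with mean zero, and let $f=1$. The squared error of best approximation is $1$. For any choice of $k$ points, the residual equals $k+1$ at the remaining point, and its squared norm is $k+1$.
\end{example}

It remains to choose a measure for which all the numbers $K_k(\mu)$ are small. By the theorem of Kiefer and Wolfowitz \cite{kiefer}, for each $d$ there is a probability measure $\nu$ with $K_d(\nu)=d$. One with $K_d(\nu)\le2d$ can be computed in a number of operations polynomial in $N$ and $d$ \cite{khachiyan}. Let $m=\lceil\log_2n\rceil$, and let $\nu_l$ be such a measure for $d=\min(2^l,n)$, $0\le l\le m$. We take the mixture
\begin{equation}\label{eq:mixture}
\mu=\sum_{l=0}^m\frac{\nu_l}{(l+1)(l+2)}+\frac{\upsilon}{m+2},
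\end{equation}
where $\upsilon$ is the uniform probability measure on $\Xc$. The coefficients sum to one.

\begin{corollary}\label{cor:mixture}
With the reference measure \eqref{eq:mixture}, with probability at least $1/2$,
$$
\Lambda_k\le2k^2\log_2^2(8k)\qquad\text{for all }1\le k\le n .
$$
\end{corollary}
\begin{proof}
Let $l=\lceil\log_2k\rceil$, so that $2^l\le2k$ and $l+2\le\log_2(8k)$. The numbers $K_k$ increase with $k$, and $\mu\ge\nu_l/((l+1)(l+2))$. Hence
$$
K_k(\mu)\le(l+1)(l+2)\,2^{l+1}\le4k\log_2^2(8k).
$$
By Theorem \ref{th:hierarchical} and Markov's inequality, the bound on $\Lambda_k$ fails with probability at most $1/(k\log_2^2(8k))$. The sum of these numbers over $2^j\le k<2^{j+1}$ is at most $(j+3)^{-2}$, and $\sum_{j\ge0}(j+3)^{-2}\le1/2$.
\end{proof}

\section{A numerical example}\label{sec:example}

We compute the distribution of the ordering \eqref{eq:chain} exactly for
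$$
A=\begin{pmatrix}1&2&2\\2&-2&1\\2&1&-2\end{pmatrix},
$$
whose columns are orthogonal and have norm $3$. The diagonals of $P_{V_1}$ and $P_{V_2}$ are $p=(1,4,4)/9$ and $q=(5,8,5)/9$. The first pivot row has distribution $p$. Under $\gamma_{V_2}$, the row $x_3$ that is left out of $S_2$ must have distribution $(4,1,4)/9$.

In the call $\Extend(V_1,V_2,\{x_1\})$, the weights are $c=(5,2,20)/9$. The first index $i$ is thus selected with probabilities $(5,2,20)/27$. If $i\neq x_1$, it is excluded from $S_2$, so $x_3=i$. If $i=x_1$, the set $S_2$ follows $\gamma_{V_2}$ conditioned to contain $x_1$. Table \ref{tab:joint} gives the resulting joint distribution, and its two marginals are the required ones.

\begin{table}[h]
$$
\begin{array}{|c|ccc|c|}
\hline
 & x_3=1 & x_3=2 & x_3=3 & \text{total}\\ \hline
x_1=1 & 0 & 1 & 8 & 9\\
x_1=2 & 8 & 0 & 28 & 36\\
x_1=3 & 28 & 8 & 0 & 36\\ \hline
\text{total} & 36 & 9 & 36 & 81\\ \hline
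\end{array}
$$
\caption{Joint distribution of the first and last pivot rows, multiplied by $81$.}\label{tab:joint}
\end{table}

The last pivot has modulus $9/2$, $9$ or $9/2$ according as $x_3=1$, $2$ or $3$. Its mean square is $27=3\dist(a_3,V_2)^2$, so \eqref{eq:column} is an equality here. For comparison, suppose that each pivot is drawn with probability proportional to the squared entries of the current column, which is the extension by a conditional DPP. Then $\Pbb(x_3=1)=26/45$ instead of $4/9$, and $S_2$ does not follow $\gamma_{V_2}$.

\appendix

\section{Standard properties of projection determinantal point processes}\label{app:dpp}

Let the columns of $Q$ be an orthonormal basis of $V$, so that $\gamma_V(S)=\det(Q_S)^2$ and $P_V=QQ^T$.

\begin{proof}[Proof of Proposition \ref{prop:conditioning}]
Let $w^T$ be the $i$-th row of $Q$, and let $B$ be obtained from $Q$ by replacing this row with zero. By the Cauchy--Binet formula,
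$$
\gamma_V(\xi_i=0)=\det(B^TB)=\det(I-ww^T)=1-p_i .
$$
If $p_i<1$, then $B$ has rank $k$ and its columns span $V^{i,0}$. Its minors equal those of $Q$ on the sets that avoid $i$, and they vanish on the other sets. Hence $\gamma_{V^{i,0}}=\gamma_V(\,\cdot\mid\xi_i=0)$.

If $p_i>0$, choose $Q$ with first column $z/\sqrt{p_i}$. The other columns then form a basis of $V\cap e_i^\perp$. Let $B'$ be obtained by replacing the first column with $e_i$, so that its columns form a basis of $V^{i,1}$. If $i\notin S$, then $\det(B'_S)=0$. If $i\in S$, expansion along the row $i$ gives $\det(Q_S)=\sqrt{p_i}\det(B'_S)$. Hence $\gamma_{V^{i,1}}=\gamma_V(\,\cdot\mid\xi_i=1)$.

Finally, \eqref{eq:update} follows from the orthogonal decompositions
$$
V=(V\cap e_i^\perp)\oplus\Rbb z,\qquad V+\Rbb e_i=V\oplus\Rbb(e_i-z)=V^{i,0}\oplus\Rbb e_i,
$$
together with $\Vert z\Vert^2=p_i$ and $\Vert e_i-z\Vert^2=1-p_i$.
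\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:error}]
Let $B=(Q,f)$. If $S$ is unisolvent and $i\notin S$, the determinant formula for a Schur complement gives $\det(B_{S\cup\{i\}})^2=\det(Q_S)^2\,(R_{V,S}f)_i^2$. Each set of $k+1$ points can be written as $S\cup\{i\}$ in $k+1$ ways. Therefore, by the Cauchy--Binet formula,
$$
\Ebb\big(\Vert R_{V,S}f\Vert^2\big)\le(k+1)\sum_{|T|=k+1}\det(B_T)^2=(k+1)\det(B^TB)=(k+1)\dist(f,V)^2 .
$$
The second statement follows by summing over $f=e_i$, since $\sum_i\dist(e_i,V)^2=N-k$.
\end{proof}

\end{document}
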